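\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Pic}{\operatorname{Pic}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Exponential growth of the gonality of dynatomic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dynatomic curve $X_1(n)$ parametrizes complex polynomials $z^d+c$ with a marked point of period $n$. Doyle and Poonen bounded its gonality from below by a linear function of $n$, while the evident upper bound is exponential. We prove that the gonality equals $(d-1)d^{n-2}+O(nd^{n/2})$, and we obtain the analogous formula for preperiodic points. We deduce that, over the function field of a complex curve of gonality $\gamma$, a polynomial $z^d+c$ with nonconstant $c$ has at most $18d\log_d\gamma+O_d(1)$ preperiodic points. This order of growth is optimal.

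2020 Mathematics Subject Classification, Primary 14H51, 37P35 (Secondary 14J60, 37P45).
\end{abstract}

\maketitle

\section{Introduction}

\emph{Dynatomic curves} are the dynamical counterparts of modular curves. Fix $d\ge2$, put $f(z)=z^d+c$, and factor the equation of the points of period dividing $n$ as
\begin{equation}\label{factor}
f^n(z)-z=\prod_{e|n}\Phi_e(z,c).
\end{equation}
The curve $X_1(n)$ is the smooth projective model of the plane curve $\Phi_n=0$, and $X_0(n)$ is its quotient by the automorphism $(z,c)\mapsto(f(z),c)$. The \emph{gonality} $\gon X$ of a curve $X$ is the least degree of a nonconstant map $X\to\PP^1$. The gonality of $X_1(n)$ governs periodic points over function fields and, up to finitely many exceptions, over number fields of bounded degree. It is therefore a basic invariant for the uniform boundedness conjecture of Morton and Silverman \cite{MS}.

For classical modular curves, Abramovich \cite{A} showed that the gonality is comparable to the degree over the $j$-line. For dynatomic curves, Morton \cite{Mo} computed the genus, and Doyle and Poonen \cite{DP} proved that the gonality tends to infinity. In characteristic zero they use the Castelnuovo--Severi inequality and obtain
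$$
\gon X_1(n)\ge\gon X_0(n)\ge\Bigl(\frac12-\frac1{2d}-o(1)\Bigr)n .
$$
They conclude that the number of preperiodic points of $z^d+c$ over a function field, for nonconstant $c$, is bounded in terms of the gonality $\gamma$ of the field. Ji and Xie \cite{JX} have since proved that the gonality tends to infinity in general non-isotrivial one-parameter families. However, the degree of $X_1(n)$ over the $c$-line is about $d^n$, and to our knowledge the true order of growth of the gonality has remained open, even for $d=2$. The gap matters for applications: a linear lower bound allows periods of size $O(\gamma)$, and counting the points of such periods gives a bound exponential in $\gamma$.

In this paper we close the gap. We prove (Theorem \ref{main}) that, for all $d,n\ge2$,
\begin{equation}\label{intro}
(d-1)d^{n-2}-\frac n2\,d^{n/2}\ \le\ \gon X_1(n)\ \le\ (d-1)d^{n-2}.
\end{equation}
For points of preperiod $m\ge1$ the same bounds hold after multiplication by $d^{m-1}$. We then show (Theorem \ref{log}) that the number of preperiodic points over a complex function field of gonality $\gamma$ is at most
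$$
18\,d\log_d\gamma+C(d).
$$
There are examples with arbitrarily large $\gamma$ and at least $d\log_d\gamma$ preperiodic points. In other terms, the gonality of a curve parametrizing an arbitrary configuration of preperiodic points, such as the curves of \cite{D}, grows exponentially with the size of the configuration.

Our starting point is to use the points of an orbit as projective coordinates. This realizes $X_1(n)$ as a component of a complete intersection of $n-1$ hypersurfaces of degree $d$ in $\PP^n$. The same coordinates were used in \cite{FHS} for the quadratic preimage curves $f^n(z)=a$. Those curves form a tower of double covers, from which their gonality was found in \cite{FH}; no such tower is available for $X_1(n)$. Lazarsfeld \cite[Exercise 4.12]{L} bounded the gonality of \emph{smooth} complete intersections by the vector bundle method of Reider and Lazarsfeld \cite{R,L}; see also \cite{HLU}. Our complete intersection is reducible, and gonality can drop under specialization. The main technical step is thus a version of Lazarsfeld's bound for a single component. It applies when the remaining components meet that component sufficiently often, and parabolic bifurcations supply the required intersections.

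The method needs characteristic zero, both for Bogomolov's inequality and for the smoothness of dynatomic curves. In general it does not determine the error term in (\ref{intro}) exactly.

\section{Notation and Conventions}\label{notation}

Curves are defined over $\CC$, and the integer $d\ge2$ is fixed. We write $\mu_d$ for the group of $d$-th roots of unity, $\phi$ for Euler's function, and $f^n$ for the $n$-th iterate of $f=z^d+c$. Periods and preperiods are always exact, and the fixed point $z=\infty$ is disregarded. The polynomial $\Phi_n\in\ZZ[z,c]$ is monic in $z$. Its degree $\nu(n)$ in $z$ satisfies $d^n-2d^{n/2}\le\nu(n)\le d^n$.

The gonality of an irreducible curve, or of its function field, is that of the smooth projective model. For a map $X'\to X$ of degree $q\ge1$ one has the standard inequalities
\begin{equation}\label{cover}
\gon X\le\gon X'\le q\gon X .
\end{equation}

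For $m,n\ge1$ and $\zeta\in\mu_d\setminus\{1\}$, put
$$
Y^\zeta(m,n):=\{(z,c)\in\mathbb A^2\ |\ \Phi_n(\zeta f^{m-1}(z),c)=0\}.
$$
These $d-1$ curves make up the closure of the set of pairs $(z,c)$ for which $z$ has preperiod $m$ and period $n$. The curve $Y^\zeta(1,n)$ is isomorphic to $\{\Phi_n=0\}$, so the periodic case is the case $m=1$.

We use the following known results.

\smallskip
(A) If $p$ has period $e$ and multiplier $\lambda$ under $z^d+c_0$, where $c_0\in\CC$, then $\Phi_n(p,c_0)=0$ if and only if either $n=e$, or $n=eq$ and $\lambda$ is a root of unity of order $q>1$, \cite[Theorem 4.5]{S}.

\smallskip
(B) The affine curves $Y^\zeta(m,n)$ are smooth and irreducible. For $m=1$ this is due to Douady--Hubbard, Bousch, Lau--Schleicher, Morton and Gao--Ou; see \cite{GO}. For general $m$ it is Gao's theorem \cite{G}.

\smallskip
(C) A complex polynomial $z^d+c_0$ has at most one cycle whose multiplier is a root of unity. If this cycle has length $e$ and its multiplier has order $q$, then each of its points is a root of $f^N(z)-z$ of multiplicity $q+1$ whenever $eq\,|\,N$. If $0$ is preperiodic but not periodic, all cycles are repelling. See \cite[\S\S10, 14]{Mi}.

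\smallskip
(D) (Bogomolov's inequality.) A rank two bundle on a smooth projective surface in characteristic zero which is slope semistable for an ample divisor satisfies $c_1^2\le4c_2$, \cite[Theorem 3.4.1]{HL}.

\section{An estimate for the gonality of a component}

The goal of this section is the following theorem.

\begin{theorem}\label{component}
Let $Z\subset\PP^r$, $r\ge2$, be a reduced curve which is a complete intersection of $r-1$ hypersurfaces of degree $d$ and whose tangent spaces have dimension at most $2$. Let $Y$ be a smooth irreducible component of $Z$, and let $Y_1,\dots,Y_s$ be the other components. Denote by $\delta_i$ the length of $Y\cap Y_i$, and put $\delta:=\sum\delta_i$. Assume that
\begin{equation}\label{hyp}
\delta_i>d\deg Y_i\quad\text{and}\quad\delta_i\ge(2d-2)\deg Y_i,\qquad i=1,\dots,s.
\end{equation}
Then
$$
\gon Y\ge(d-1)d^{r-2}-\frac\delta2 .
$$
\end{theorem}

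\begin{proof}
We rely on Lemmas \ref{surface} and \ref{nef}, which are proved below. Lemma \ref{surface} gives a smooth surface $S\supset Z$ over a field $k\supset\CC$, whose hyperplane class $H$ satisfies $Z\sim dH$ and $H^2=d^{r-2}$, and such that $\Pic S$ is generated by $H,Y_1,\dots,Y_s$. Put $Y':=\sum Y_i$. Then
\begin{equation}\label{Y2}
Y^2=Y\cdot(dH-Y')=d^r-d\deg Y'-\delta .
\end{equation}
By Lemma \ref{nef}, the intersection form is negative definite on $W:=\sum\QQ Y_i$, and the class $H_*\in H+W$ orthogonal to $W$ is nef, with $H_*^2=H_*\cdot H>0$. Set $\gamma:=\gon Y$. We claim that
\begin{equation}\label{key}
4\gamma\ge Y^2-(d-2)^2H_*^2 .
\end{equation}

To prove this we may assume that $4\gamma<Y^2$. A map $Y\to\PP^1$ of degree $\gamma$ is given by two sections generating a line bundle $A$ on $Y$. Extend scalars to $k$ and define $F$ by the exact sequence
$$
0\to F\to\OO_S^2\to A\to0 .
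$$
This is a rank two bundle with $c_1(F)=-Y$ and $c_2(F)=\gamma$. By (D) it is not $H$-semistable over $\bar k$. Its maximal destabilizing subsheaf is unique, hence defined over $k$. Being saturated of rank one, this subsheaf is invertible. We obtain $D\in\Pic S$, a finite subscheme $\xi\subset S$ and an exact sequence
$$
0\to\OO_S(-D)\to F\to I_\xi(D-Y)\to0,\qquad (Y-2D)\cdot H>0 .
$$
Computing $c_2$ gives $\gamma\ge D\cdot(Y-D)$, that is,
\begin{equation}\label{square}
(Y-2D)^2\ge Y^2-4\gamma>0 .
\end{equation}
Thus $Y-2D$ and $H_*$ both lie in the positive cone. By the Hodge index theorem,
\begin{equation}\label{upper}
(Y-2D)\cdot H_*>0 .
\end{equation}

The inclusion $\OO_S(-D)\to\OO_S^2$ is given by two sections of $\OO_S(D)$. Suppose that they are linearly dependent. Then $\OO_S(-D)$ lies in a constant summand $\OO_S\subset\OO_S^2$, and this summand meets $F$ in $\OO_S(-Y)$. So $D-Y$ is effective, contrary to $(Y-2D)\cdot H>0$. Hence $h^0(\OO_S(D))\ge2$, and over $\bar k$ some member of $|D|$ passes through a point outside $Z$. Since $H_*$ is nef and is positive on every irreducible curve other than the $Y_i$, we get
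\begin{equation}\label{lower}
D\cdot H_*>0 .
\end{equation}

By the description of $\Pic S$ we have $D\in aH_*+W$ for an \emph{integer} $a$, and also $Y\in dH_*+W$. The inequalities (\ref{upper}) and (\ref{lower}) say that $0<a<d/2$. As $W$ is negative definite,
$$
(Y-2D)^2\le(d-2a)^2H_*^2\le(d-2)^2H_*^2 .
$$
Together with (\ref{square}) this proves (\ref{key}).

Finally, (\ref{Y2}), (\ref{key}), Lemma \ref{nef}(iii) and (\ref{hyp}) yield
$$
4\gamma\ge\bigl(d^2-(d-2)^2\bigr)d^{r-2}-(2d-2)\deg Y'-\delta\ge4(d-1)d^{r-2}-2\delta .
$$
\end{proof}

It remains to prove the two lemmas. Let $g_0,\dots,g_{r-2}$ be the equations of $Z$. Put $k:=\CC(t_1,\dots,t_{r-2})$, where the $t_i$ are independent variables, and define
$$
S:=\{g_1-t_1g_0=\dots=g_{r-2}-t_{r-2}g_0=0\}\subset\PP^r_k .
$$

\begin{lemma}\label{surface}
$S$ is a smooth geometrically connected surface with $H^2=d^{r-2}$ and $Z\sim dH$. The group $\Pic S$ is generated by $H,Y_1,\dots,Y_s$.
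\end{lemma}

\begin{proof}
The curve $Z$ is cut out on $S$ by $g_0$. Put $U:=\PP^r_\CC\setminus\{g_0=0\}$. Then $S\setminus Z$ is the generic fiber of the morphism $(g_i/g_0)_i:U\to\mathbb A^{r-2}$. It is nonempty because $\dim S\ge2$, so it is a smooth surface.

At a geometric point of $Z$ the differentials $dg_0,\dots,dg_{r-2}$ are independent, unless the point is singular on $Z$. The singular points are finite in number and defined over $\CC$. At each of them there is, up to a scalar, exactly one relation $\sum a_i\,dg_i=0$, and we may take $a_i\in\CC$. Since $a_0+\sum_{i\ge1}a_it_i\ne0$, this is not a relation among the forms $dg_i-t_i\,dg_0$. Hence $S$ is a smooth surface along $Z$ as well. As a complete intersection it is geometrically connected and has degree $d^{r-2}$.

Every divisor on the generic fiber extends to the smooth variety $U$ by taking its closure. Therefore $\Pic(S\setminus Z)$ is generated by $H$, and $\Pic S$ is generated by $H$ and the components of $Z$. The relation $Y\sim dH-Y'$ eliminates $Y$.
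\end{proof}

\begin{lemma}\label{nef}
Under the assumption (\ref{hyp}) the following statements hold.

(i) The matrix $(Y_i\cdot Y_j)$ is negative definite.

(ii) Let $T\in W$ be the divisor for which $H_*=H+T$ is orthogonal to $W$. Then $T\ge0$. In particular, $H_*$ is nef, it is positive on all irreducible curves other than the $Y_i$, and $H_*^2=H_*\cdot H>0$.

(iii) $(d-2)^2H_*^2\le(d-2)^2d^{r-2}+(d-2)\deg Y'$.
\end{lemma}

\begin{proof}
We have $Y'\cdot Y_i=d\deg Y_i-\delta_i<0$. So (i) follows from the identity
$$
\Bigl(\sum x_iY_i\Bigr)^2=\sum_ix_i^2\,(Y'\cdot Y_i)-\sum_{i<j}(x_i-x_j)^2\,(Y_i\cdot Y_j).
$$

Next, any $R\in W$ with $R\cdot Y_i\le0$ for all $i$ is effective. Indeed, write $R=R_+-R_-$ with effective divisors having no common component. Then $R_-^2=R_+\cdot R_--R\cdot R_-\ge0$, so $R_-=0$ by (i).

Since $T\cdot Y_i=-\deg Y_i$, this proves (ii). It also applies to $R=Y'-(d-2)T$, because $R\cdot Y_i=(2d-2)\deg Y_i-\delta_i\le0$. Hence $(d-2)\,H\cdot T\le\deg Y'$. Now (iii) follows from $H_*^2=d^{r-2}+H\cdot T$.
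\end{proof}

\section{Construction of a special complete intersection in $\PP^r$}\label{construction}

Fix $m,n\ge1$ and $\zeta\in\mu_d\setminus\{1\}$, and put $r:=m+n-1$. Let $z_0,\dots,z_{r-1},w$ be homogeneous coordinates on $\PP^r$. Set $z_r:=\zeta z_{m-1}$ and
$$
h_i:=z_{i+1}w^{d-1}-z_i^d\quad(0\le i\le r-1),\qquad Z:=\{h_0=h_1=\dots=h_{r-1}\}.
$$
On the affine part $w=1$ of $Z$ we denote by $c$ the common value of the $h_i$.

\begin{proposition}\label{model}
$Z$ is a reduced complete intersection curve whose tangent spaces have dimension at most $2$. Moreover:

(i) its irreducible components are smooth projective models $Y_e$ of the curves $Y^\zeta(m,e)$, for $e\,|\,n$;

(ii) at every point of $Z\cap\{w=0\}$ the affine coordinates $z_i$ have simple poles and $c$ has a pole of order $d$, and $\deg Y_e=d^{m-2}\nu(e)$;

(iii) for every proper divisor $e$ of $n$ the length of $Y_e\cap Y_n$ equals
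$$
\delta_e=(d-1)\,e\,\phi(n/e)\deg Y_e .
$$
\end{proposition}

\begin{proof}
The affine part of $Z$ is defined by the equations $z_{i+1}=z_i^d+c$. Put $z:=z_0$ and $p:=\zeta f^{m-1}(z)$, so that $f^n(p)=f^r(z)$. Eliminating $z_1,\dots,z_{r-1}$ identifies this affine part, as a scheme, with the plane curve
\begin{equation}\label{plane}
f^n(p)-p=\prod_{e|n}\Phi_e(p,c)=0 .
\end{equation}
The scheme $Z\cap\{w=0\}$ is given by $z_0^d=\dots=z_{r-1}^d$. It consists of the $d^{r-1}$ reduced points
\begin{equation}\label{infinity}
(\varepsilon_0:\dots:\varepsilon_{r-1}:0),\qquad\varepsilon_i\in\mu_d .
\end{equation}
So $Z$ is a complete intersection curve, smooth and transversal to $\{w=0\}$ at these points. Every component of $Z$ contains such a point. Hence $Z$ is generically reduced and, being Cohen--Macaulay, reduced. The assertion on tangent spaces and (i) now follow from (\ref{plane}) and (B).

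The pole orders in (ii) are read off from (\ref{infinity}) and $c=z_1-z_0^d$. The degree of the function $c$ on $Y_e$ is $\deg_z\Phi_e(p,c)=d^{m-1}\nu(e)$. It also equals $d\deg Y_e$, and (ii) follows.

To prove (iii), consider on $Y_e$ the function
$$
\lambda:=(f^e)'(p)=d^e\,(\zeta z_{m-1}z_m\cdots z_{m+e-2})^{d-1}.
$$
It is regular on the affine part, and by (ii) it has degree $(d-1)e\deg Y_e$. Put $q:=n/e>1$. The curves $Y_e$ and $Y_n$ do not meet at infinity. By (A), at a point of $Y_e\cap Y_n$ the period of $p$ is $e$, the value of $\lambda$ is a primitive $q$-th root of unity, and no third component of $Z$ is present. Conversely, suppose that $\lambda$ takes such a value at a point of $Y_e$. Then $p$ has period $e$, since otherwise (A) would give $\lambda=1$. So the point lies on $Y_n$.

Near such a point the polynomial $Q:=(f^n(p)-p)/(f^e(p)-p)$ is a local equation of $Y_n$ in the plane. Differentiate the identity $f^n(p)-p=Q\cdot(f^e(p)-p)$ with respect to $p$ and restrict to $Y_e$. This gives
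$$
Q_{|Y_e}=\frac{\lambda^q-1}{\lambda-1}.
$$
Thus $Y_e\cap Y_n$ is the scheme-theoretic preimage under $\lambda$ of the set of primitive $q$-th roots of unity. Its length is $\phi(q)\deg\lambda$.
\end{proof}

\section{Estimates for fields generated by preperiodic points}

In this section $c$ is a variable, $K_0:=\CC(c)$, and $f$ acts on an algebraic closure $\overline{K_0}$. The polynomials $f^n(z)-z$ are separable, as one sees by setting $c=0$. Hence the roots of $\Phi_n$ are exactly the points of period $n$. All preperiodic points are integral over $\CC[c]$, and $0$ is not one of them. For a finite extension $L/K_0$ put
$$
\rho(L):=\frac{\gon L}{[L:K_0]}\le1 .
$$
We bound $\rho(L)$ and $[L:K_0]$ from below when $L$ is generated by preperiodic points. The tool is the following classical observation.

\begin{lemma}\label{fixed}
Let $\sigma$ be an automorphism of a smooth projective curve, and let $u$ be a rational function with $u\circ\sigma\ne u$. Then $\sigma$ has at most $2\deg u$ fixed points.
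\end{lemma}

\begin{proof}
After a M\"obius transformation, $u$ is finite at all fixed points. The nonzero function $u\circ\sigma-u$ vanishes at each of them and has at most $2\deg u$ poles.
\end{proof}

The first estimate concerns periodic points. The monodromy argument in its proof goes back to the work of Bousch and Morton, see \cite{Mo}.

\begin{proposition}\label{cycles}
Let $P\subset\overline{K_0}$ be a union of cycles of length at most $n$, and let $L:=K_0(P)$. Then
$$
\rho(L)\ge\tfrac12(2d^n)^{-8}\qquad\text{and}\qquad[L:K_0]\ge d^{(|P|-C_0)/2},
$$
where $C_0$ depends only on $d$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of all points of period at most $n$, so that $|\Sigma|\le2d^n$. Let $\Omega:=K_0(\Sigma)$ and $G:=\operatorname{Gal}(\Omega/K_0)$. The group $G$ acts faithfully on $\Sigma$ and commutes with $f$. Since $\mathbb A^1$ is simply connected, $G$ is generated by the inertia groups of the places lying over points $c_0\in\CC$.

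We claim that such an inertia group $I$ acts trivially outside a union of at most two cycles. A point moved by $I$ has the same reduction as another point of $\Sigma$. This reduction is a multiple root of $f^{n!}(z)-z$, so it belongs to the cycle described in (C). Let $e$ and $q$ be as in (C). At most $e(q+1)$ points of $\Sigma$ reduce into this cycle, and by (A) they form cycles of length $e$ or $eq$. If $q=1$, there are at most two such cycles. If $q>1$, the points of the reduced cycle are simple roots of $f^e(z)-z$, so at most one cycle has length $e$. At most one has length $eq$, because $e(q+1)<2eq$. The claim follows.

A permutation of $\Sigma$ which commutes with $f$ and is supported on at most two cycles is determined by two points and their images. So there are at most $|\Sigma|^4$ such permutations. This bounds both $|I|$ and the size of the conjugacy class of any $\sigma\in I$. The centralizer of $\sigma$ preserves the set of places fixed by $\sigma$. Hence $\sigma$ fixes at least $|G|/|\Sigma|^8$ places of $\Omega$.

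Let $u\in L$ be a function of degree $\gon L$. As an element of $\Omega$ it has degree $\rho(L)|G|$. If $u\in K_0$, then $\rho(L)=1$. Otherwise $u$ is moved by some inertia element as above, and Lemma \ref{fixed} gives $2\rho(L)\ge|\Sigma|^{-8}$. This proves the first inequality.

By the claim, $G$ acts on the set of cycles in $\Sigma$ through a group generated by transpositions. Such a group is the product of the full symmetric groups of its orbits. By (B), the $r_e:=\nu(e)/e$ cycles of length $e$ form one orbit. If $P$ contains $j_e$ of them, then
$$
[L:K_0]\ge\prod_e r_e(r_e-1)\cdots(r_e-j_e+1).
$$
The factor indexed by $e$ is at least $(r_e!)^{j_e/r_e}\ge(r_e/3)^{j_e}$. This is at least $d^{ej_e/2}$ once $e$ exceeds a constant $e_0(d)$. The remaining factors are at least $1$. So we may take for $C_0$ the number of all points of period at most $e_0(d)$.
\end{proof}

The second estimate adds the strictly preperiodic points, one Kummer extension at a time. For a single orbit a tower of this kind is used in \cite{DP}.

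\begin{proposition}\label{tails}
Let $\Pi\subset\overline{K_0}$ be a finite set with $f(\Pi)\subset\Pi$ and $\mu_d\Pi=\Pi$, and let $P$ be the set of its periodic points. Then $|\Pi|=d(|P|+t)$ for an integer $t\ge0$, and
$$
[K_0(\Pi):K_0(P)]=d^t,\qquad\rho(K_0(\Pi))\ge\min\Bigl\{\rho(K_0(P)),\frac1{4d}\Bigr\}.
$$
\end{proposition}

\begin{proof}
The group $\mu_d$ acts freely on $\Pi$. The points of preperiod at most $1$ form the set $\mu_dP$, which has $d|P|$ elements. Let $w_1,\dots,w_t$ represent the other $\mu_d$-orbits, in order of nondecreasing preperiod. Put
$$
L_j:=K_0(P,w_1,\dots,w_j),\qquad v_j:=f(w_j).
$$
The $v_j$ are distinct, $v_j\in L_{j-1}$, and $w_j^d=v_j-c$. We claim that
\begin{equation}\label{zeros}
v_j-c\ \text{ has at least }\ \tfrac12[L_{j-1}:K_0]\ \text{ simple zeros in }L_{j-1}.
\end{equation}

Let $v_j$ have preperiod $m\ge1$ and period $n$. Then $K_0(v_j)$ is the function field of some $Y^\zeta(m,n)$, with $v_j=z$. By Proposition \ref{model}(ii), the function $z-c$ has degree $[K_0(v_j):K_0]=d^{m-1}\nu(n)$, and all its zeros lie on the affine curve. These zeros are simple, because the cover of $Y^\zeta(m,n)$ obtained by extracting a $d$-th root of $z-c$ is the smooth curve $Y^\zeta(m+1,n)$.

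The zeros correspond to the parameters $c_0$ with $\Phi_n(\zeta f^m(0),c_0)=0$. For each of them the point $0$ is preperiodic. If $0$ is periodic, then $f^m(0)$ and $\zeta f^m(0)$ are periodic points with the same image. Hence they coincide, so $f^m(0)=0$ and $\Phi_n(0,c_0)=0$. There are at most $\nu(n)/d$ such parameters, since this is the degree of $z$ on $X_1(n)$. Thus $0$ is not periodic for at least half of the zeros.

Fix one of the latter zeros $c_0$ and a place $\mathfrak p$ of $L_{j-1}$ over it. To prove (\ref{zeros}) it suffices to show that $\mathfrak p$ is unramified over $K_0$. By (C) all cycles of $z^d+c_0$ are repelling, so $L_0$ is unramified over $c_0$. It remains to check that $v_i(\mathfrak p)\ne c_0$ for $i<j$. The elements $v_i$ and $v_j$ are distinct roots of $f^{m+N}(z)-f^m(z)$, where $N$ is a common multiple of their periods. For $c=c_0$, the derivative of this polynomial at $z=c_0$ equals
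$$
(f^m)'(c_0)\,\bigl((f^N)'(f^m(c_0))-1\bigr).
$$
It is nonzero, because the orbit of $c_0$ avoids $0$ and ends in a repelling cycle. Since $v_j(\mathfrak p)=c_0$, we conclude that $v_i(\mathfrak p)\ne c_0$. This proves (\ref{zeros}).

By (\ref{zeros}), the extension $L_j/L_{j-1}$ is cyclic of degree $d$, and a generator $\sigma$ of its Galois group fixes at least $\frac12[L_{j-1}:K_0]$ places. Let $u\in L_j$ have degree $\gon L_j$. If $u$ is $\sigma$-invariant, then $\gon L_j\ge d\gon L_{j-1}$. If not, Lemma \ref{fixed} gives $\gon L_j\ge\frac14[L_{j-1}:K_0]$. So $\rho(L_j)\ge\min\{\rho(L_{j-1}),1/(4d)\}$, and the proposition follows by induction on $j$.
\end{proof}

\section{Main results}

We first apply Theorem \ref{component} to the curve constructed in Section \ref{construction}.

\begin{theorem}\label{main}
For all $d\ge2$, $n\ge2$, $m\ge1$ and $\zeta\in\mu_d\setminus\{1\}$,
$$
d^{m-1}\Bigl((d-1)d^{n-2}-\frac n2\,d^{n/2}\Bigr)\le\gon Y^\zeta(m,n)\le d^{m-1}(d-1)d^{n-2}.
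$$
In particular, $\gon X_1(n)\sim(d-1)d^{n-2}$ as $n\to\infty$.
\end{theorem}

\begin{proof}
We keep the notation of Proposition \ref{model}; here $r=m+n-1\ge2$. For $\eta\in\mu_d$ the function $z_0-\eta z_1$ has only simple poles on $Z$. They are the $(d-1)d^{r-2}$ points (\ref{infinity}) with $\varepsilon_0\ne\eta\varepsilon_1$. For a suitable $\eta$ one of these points lies on $Y_n$, so the function is nonconstant on $Y_n$. This gives the upper bound.

If $n=2$, or if $d=2$ and $n\in\{3,4,6\}$, the asserted lower bound is negative. In all other cases $\phi(n)\ge2$, and $\phi(n)\ge4$ if $d=2$. Since $e\,\phi(n/e)\ge\phi(n)$, Proposition \ref{model}(iii) shows that (\ref{hyp}) holds for $Y=Y_n$. Moreover,
$$
\delta=(d-1)d^{m-2}\sum_{e|n,\ e<n}e\,\phi(n/e)\,\nu(e)\le(d-1)d^{m-2}\,n\sum_{1\le e\le n/2}d^e\le n\,d^{m-1}d^{n/2}.
$$
Theorem \ref{component} now gives the lower bound.
\end{proof}

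\begin{corollary}\label{consequences}
There is a constant $\kappa=\kappa(d)>0$ with the following properties.

(i) $\gon Y^\zeta(m,n)\ge\kappa\,d^{m+n-1}$ for all $m,n\ge1$.

(ii) $\kappa\,d^n/n\le\gon X_0(n)\le d^n/n$ for all $n\ge1$.

(iii) There are only finitely many pairs $(z,c)$ of algebraic numbers such that $z$ has period $n$ and $[\QQ(z,c):\QQ]<\kappa\,d^n/2$.
\end{corollary}

\begin{proof}
For $n$ larger than a constant depending on $d$, (i) follows from Theorem \ref{main}. For each of the remaining $n$, write the function field of $Y^\zeta(m,n)$ as $K_0(z)$ and apply Proposition \ref{tails} to $\Pi=\mu_d\{f^j(z)\ |\ j\ge0\}$. Here $[K_0(P):K_0]=\nu(n)$, so
$$
\gon Y^\zeta(m,n)\ge d^{m-1}\nu(n)\min\Bigl\{\frac1{\nu(n)},\frac1{4d}\Bigr\}.
$$
This completes the proof of (i). Statement (ii) follows from (i) and (\ref{cover}), since $X_1(n)\to X_0(n)$ has degree $n$ and $c$ has degree $\nu(n)/n$ on $X_0(n)$. Statement (iii) follows from (i) and Frey's theorem \cite{F}: a geometrically irreducible curve over a number field with infinitely many points of degree at most $N$ has gonality at most $2N$ over $\CC$.
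\end{proof}

We can now count preperiodic points over function fields.

\begin{theorem}\label{log}
There is a constant $C=C(d)$ with the following property. If $K$ is the function field of a complex curve of gonality $\gamma$ and $c\in K\setminus\CC$, then $z^d+c$ has at most
$$
18\,d\log_d\gamma+C
$$
preperiodic points in $K$.
\end{theorem}

\begin{proof}
Regard $K$ as a subfield of $\overline{K_0}$, where $K_0=\CC(c)$. Any nonempty finite set of preperiodic points in $K$ lies in a set $\Pi\subset K$ as in Proposition \ref{tails}. So it suffices to bound $|\Pi|=d(|P|+t)$.

Let $n$ be the largest length of a cycle in $P$. Then $K$ contains the function field of $X_1(n)$. By (\ref{cover}) and Corollary \ref{consequences}(i) we have $\kappa d^n\le\gamma$. The field $L:=K_0(\Pi)$ satisfies $\gon L\le\gamma$, and Propositions \ref{cycles} and \ref{tails} give $\rho(L)\ge\frac12(2d^n)^{-8}$. Therefore
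$$
[L:K_0]\le2\gamma\,(2\gamma/\kappa)^8 .
$$
The same two propositions also give
$$
[L:K_0]\ge d^{\,t+(|P|-C_0)/2}\ge d^{\,(|\Pi|/d-C_0)/2}.
$$
Comparing the two estimates and taking logarithms proves the theorem.
\end{proof}

We end with two examples. First, let $K$ be the function field of $X_1(n)$, $n\ge2$. Its gonality $\gamma$ is less than $d^{n-1}$ and tends to infinity with $n$. The field contains the $dn$ preperiodic points $\eta f^j(z)$, where $\eta\in\mu_d$ and $0\le j<n$. So Theorem \ref{log} becomes false if $18$ is replaced by any number less than $1$.

Second, let $d=2$, $m=1$, and let $n\ge5$ be prime. Then $Z$ is the union of $X_1(n)$ and a line, and $\delta=n-1$. The function $z_0+z_1$ has $2^{n-2}$ poles on $Z$, one of which lies on the line. Together with (\ref{Y2}) and (\ref{key}) this gives
$$
2^{n-2}-\frac{n+1}4\le\gon X_1(n)\le2^{n-2}-1 .
$$
In particular, the curve of points of period five of quadratic polynomials has gonality exactly $7$.

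\begin{thebibliography}{HLU}

\bibitem[A]{A} D. Abramovich, A linear lower bound on the gonality of modular curves, Internat. Math. Res. Notices (1996), no. 20, 1005--1011.

\bibitem[D]{D} J. R. Doyle, Dynamical modular curves for quadratic polynomial maps, Trans. Amer. Math. Soc. 371 (2019), 5655--5685.

\bibitem[DP]{DP} J. R. Doyle, B. Poonen, Gonality of dynatomic curves and strong uniform boundedness of preperiodic points, Compos. Math. 156 (2020), 733--743.

\bibitem[FH+]{FH} X. Faber, B. Hutz, P. Ingram, R. Jones, M. Manes, T. J. Tucker, M. E. Zieve, Uniform bounds on pre-images under quadratic dynamical systems, Math. Res. Lett. 16 (2009), 87--101.

\bibitem[FHS]{FHS} X. Faber, B. Hutz, M. Stoll, On the number of rational iterated preimages of the origin under quadratic dynamical systems, Int. J. Number Theory 7 (2011), 1781--1806.

\bibitem[F]{F} G. Frey, Curves with infinitely many points of fixed degree, Israel J. Math. 85 (1994), 79--83.

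\bibitem[G]{G} Y. Gao, Preperiodic dynatomic curves for $z\mapsto z^d+c$, Fund. Math. 233 (2016), 37--69.

\bibitem[GO]{GO} Y. Gao, Y. Ou, The dynatomic periodic curves for polynomial $z\mapsto z^d+c$ are smooth and irreducible, Sci. China Math. 57 (2014), 1175--1192.

\bibitem[HLU]{HLU} J. Hotchkiss, C. C. Lau, B. Ullery, The gonality of complete intersection curves, J. Algebra 560 (2020), 579--608.

\bibitem[HL]{HL} D. Huybrechts, M. Lehn, The geometry of moduli spaces of sheaves, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[JX]{JX} Z. Ji, J. Xie, Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation, preprint, 2026.

\bibitem[L]{L} R. Lazarsfeld, Lectures on linear series, in: Complex algebraic geometry (Park City, 1993), Amer. Math. Soc., 1997, 161--219.

\bibitem[Mi]{Mi} J. Milnor, Dynamics in one complex variable, 3rd ed., Princeton Univ. Press, 2006.

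\bibitem[Mo]{Mo} P. Morton, On certain algebraic curves related to polynomial maps, Compositio Math. 103 (1996), 319--350.

\bibitem[MS]{MS} P. Morton, J. H. Silverman, Rational periodic points of rational functions, Internat. Math. Res. Notices (1994), no. 2, 97--110.

\bibitem[R]{R} I. Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces, Ann. of Math. 127 (1988), 309--316.

\bibitem[S]{S} J. H. Silverman, The arithmetic of dynamical systems, Grad. Texts in Math. 241, Springer, 2007.

\end{thebibliography}

\end{document}
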